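# Which rational series count?

Claude

*Autonomous unpublished manuscript*

**Abstract.** An automaton with integer weights computes a signed count of runs. We ask when the same function is an unsigned count, that is, when a ℤ-rational series is ℕ-rational. For series of polynomial growth we give an exact criterion and prove that the question is decidable. This was known only for commutative series. The same proof establishes Douéneau-Tabot's conjecture ℕPoly ∩ ℤSF = ℕSF, so first-order definability is decidable for polyregular functions with unary output. Without the growth restriction, we prove that ℕ-rationality is undecidable, even for nonnegative series over two letters. It follows that it is undecidable whether a stationary process of finite rank is a hidden Markov process.

## 1. Introduction

Let Σ be a finite alphabet and $K\subseteq\mathbb R$ a semiring. A series $f:\Sigma^*\to\mathbb R$ is *$K$-rational* if $f(w)=\alpha A(w)\beta$, where $A$ is a morphism into square matrices over $K$ and $\alpha,\beta$ are vectors over $K$. The ℕ-rational series are those that count accepting runs of finite automata.

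Let $\mathcal L$ be monadic second-order logic (MSO) or first-order logic (FO) on words, with order and letter predicates. For a formula $\chi$ whose free variables are first-order, let $\#\chi(w)$ be its number of satisfying assignments in $w$. Let $\mathcal N_k^{\mathcal L}$ and $\mathcal Z_k^{\mathcal L}$ be the sets of ℕ-linear and ℤ-linear combinations of functions $\#\chi$ with at most $k$ free variables. Their unions over $k$ are called ℕPoly and ℤPoly for MSO, and ℕSF and ℤSF for FO.

The class ℕPoly consists of the polyregular functions with unary output, and ℕSF of the star-free ones. The class ℤPoly is, effectively, the class of ℤ-rational series of polynomial growth, and $\mathcal Z_k^{\rm MSO}$ consists of those of growth $O(|w|^k)$ [CDL].

### The problems and the previous results

Lopez [Lop] records the following as open.

1. Can one decide whether a ℤ-rational series is ℕ-rational? This is Problem 1 of [Lop], where it is traced to Karhumäki's 1977 paper [Kar].
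2. Can one decide this for series of polynomial growth? [DT, Open question 5.55]
3. Is ℕPoly ∩ ℤSF = ℕSF? [DT, Conjecture 7.61] Can one decide whether a function in ℕPoly lies in ℕSF? [CDL]

Over one letter, ℕ-rationality is characterized by theorems of Berstel and Soittola (see [BR]). Colcombet, Douéneau-Tabot and Lopez proved that membership in ℤSF is decidable within ℤPoly [CDL, Theorem V.8]. Dörfler and Ikenmeyer determined the functional closure properties of ℕ-weighted automata [DI]. Kirsten and Quaas proved that regularity of the support of a ℤ-rational series is undecidable [KQ].

The strongest previous result on questions 2 and 3 is due to Lopez [Lop]. He answered both positively for *commutative* series, whose value does not depend on the order of the letters.

### New results

We settle all three questions. Extend series linearly to the ring $R=\mathbb Z\langle\Sigma\rangle$ of integer combinations of words, whose unit $1$ is the empty word $\varepsilon$.

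**Theorem 1.** Let $\mathcal L\in\{\mathrm{MSO},\mathrm{FO}\}$ and $f\in\mathcal Z_k^{\mathcal L}$. The following are equivalent.

- **(a)** $f$ is ℕ-rational.
- **(b)** $f\in\mathcal N_k^{\mathcal L}$.
- **(c)** For all $0\le d\le k$, all words $u_0,\dots,u_d,v_1,\dots,v_d$ and all $n$, there are $t>s\ge n$ with
$$f\big(u_0(v_1^t-v_1^s)u_1\cdots(v_d^t-v_d^s)u_d\big)\ge0.$$

For $d=0$, condition (c) says that $f\ge0$. The nonnegative series $(|w|_a-|w|_b)^2$ fails (c) for $d=2$, since its value on $(a^t-a^s)(b^t-b^s)$ is $-2(t-s)^2$.

**Theorem 2.** It is decidable whether a ℤ-rational series of polynomial growth is ℕ-rational. If it is, an ℕ-weighted automaton for it can be computed.

**Theorem 3.** ℕPoly ∩ ℤSF = ℕSF. It is decidable whether a function in ℤPoly, in particular a polyregular function with unary output, lies in ℕSF.

**Theorem 4.** There are fixed integer matrices $A(a),A(b)$, a fixed integer vector $\beta$, and a computable sequence of integer vectors $\alpha_e$ such that each series $F_e(w)=\alpha_eA(w)\beta$ is nonnegative and nonzero, and:

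- if the $e$-th Turing machine halts, $F_e$ is ℕ-rational;
- otherwise, the support of $F_e$ is not regular, so $F_e$ is not even $\mathbb R_{\ge0}$-rational.

Thus $K$-rationality of a nonnegative ℤ-rational series is undecidable for $K=\mathbb N$, $\mathbb Q_{\ge0}$ and $\mathbb R_{\ge0}$. Section 7 gives consequences for hidden Markov models and polyhedral invariants. We claim no complexity bounds in Theorems 2 and 3.

### Method

The starting point is an idea of Bläser, Curticapean, Dörfler and Ikenmeyer [BCDI], who ask which signed combinations of induced subgraph counts have a counting interpretation. They expand a function in pattern ("motif") counts and use Ramsey theory to make a hypothetical counting machine homogeneous. Its inclusion–exclusion coefficients then count accepting paths, so they cannot be negative.

We apply this idea to motifs in words and to finite automata. The expression in (c) is such an inclusion–exclusion coefficient, and Ramsey's theorem gives (a)⇒(c).

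In [BCDI], padding with isolated vertices turns every negative coefficient into an obstruction, and the converse is immediate. Words have no such padding, and negative coefficients can be absorbed by motifs of higher degree. Our main work is to show that (c) always makes this absorption possible, one degree at a time.

## 2. Motifs in words

Fix $\mathcal L$ and drop it from the notation. Put $\mathcal N_{-1}=\mathcal Z_{-1}=\{0\}$. "Definable" means definable in $\mathcal L$. A map with finite image is definable if its fibres are.

Call a morphism $\mu:\Sigma^*\to M$ *admissible* if the monoid $M$ is finite and, when $\mathcal L=\mathrm{FO}$, aperiodic. By the classical theorems of Büchi, Schützenberger and McNaughton–Papert, a language is definable exactly when an admissible morphism recognizes it.

Fix an admissible $\mu$ and an integer $k\ge0$. A *motif* of degree $j\le k$ is a tuple $\pi=(m_0,a_1,m_1,\dots,a_j,m_j)$ with $m_i\in M$ and $a_i\in\Sigma$. Let $\#\pi(w)$ count the factorizations
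$$w=w_0a_1w_1\cdots a_jw_j\qquad\text{with }\mu(w_i)=m_i\text{ for all }i.$$
Such an *occurrence* of $\pi$ is specified by a set of $j$ positions. The function $\#\pi$ is ℕ-rational and lies in $\mathcal N_j$.

A *vector* $\varphi$ assigns an integer $\varphi_\pi$ to each motif. It represents the function $\varphi(r)=\sum_\pi\varphi_\pi\,\#\pi(r)$ on $R$. It has *degree at most $\ell$* if $\varphi_\pi=0$ whenever $\deg\pi>\ell$. Define
$$C_j=\{\varphi:\ \varphi_\pi\ge0\text{ whenever }\deg\pi\ge j\},$$
$$P_j=\{r\in R:\ \#\pi(r)\ge0\text{ for all }\pi,\ \text{ and }\#\pi(r)=0\text{ whenever }\deg\pi<j\}.$$
These sets are closed under addition, $P_{j+1}\subseteq P_j$, and all words lie in $P_0$. If $\varphi\in C_j$ and $r\in P_j$, then $\varphi(r)\ge0$.

**Lemma 5.** If $0\le d\le k$ and $f\in\mathcal N_k+\mathcal Z_d$, then for some admissible $\mu$, the function $f$ is represented by a vector in $C_{d+1}$.

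*Proof.* Split each formula according to the order and equality pattern of its free variables. This leaves formulas that count tuples $x_1<\dots<x_j$. For each of them, the words with a satisfying tuple underlined form a definable language over $\Sigma\cup\underline\Sigma$.

Take one admissible morphism recognizing all these languages, and let $\mu$ be its restriction to $\Sigma^*$. Whether a tuple satisfies a formula now depends only on its motif. Negative coefficients arise only from formulas with at most $d$ free variables. ∎

Concatenate motifs by multiplying the last entry of the first with the first entry of the second. Splitting an occurrence at the boundary between two words, and extending bilinearly, gives
$$\#\pi(rr')=\sum_{\pi=\pi'\pi''}\#\pi'(r)\,\#\pi''(r'). \tag{1}$$
Define the vector $r\triangleright\varphi$ by $(r\triangleright\varphi)_\sigma=\sum_\pi\#\pi(r)\,\varphi_{\pi\sigma}$, where coefficients of degree above $k$ are zero. By (1), $(r\triangleright\varphi)(r')=\varphi(rr')$. We also have
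$$P_iP_j\subseteq P_{i+j},\qquad P_i\triangleright C_{i+j}\subseteq C_j. \tag{2}$$
If $r\in P_1$ and $\varphi$ has degree at most $\ell$, then $r\triangleright\varphi$ has degree at most $\ell-1$.

For words, write $u\le v$ if $\#\pi(u)\le\#\pi(v)$ for all $\pi$. The motifs of degree zero then force $\mu(u)=\mu(v)$, so $u\le v$ is equivalent to $v-u\in P_1$. By Dickson's lemma, there is a **finite set $W$ of words such that every word is $\ge$ some word of $W$**.

Put $\delta_N(v)=v^{N+1}-v^N$. Call a word $v$ *pumpable* if $\delta_n(v)\in P_1$ for some $n$. In that case, for all $N\ge2n$,
$$\delta_N(v)\in P_1,\qquad \delta_{N+1}(v)-\delta_N(v)=v^{N-2n}\delta_n(v)^2\in P_2. \tag{3}$$
A *$d$-test* is a sequence
$$\tau_N=u_0\,\delta_N(v_1)\,u_1\cdots\delta_N(v_d)\,u_d,$$
where the $u_i$ are words and the $v_i$ are pumpable words. A $0$-test is simply a word.

## 3. Tracking a word with bounded memory

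Keep $\mu$ and $k$ fixed. The following is the main combinatorial lemma.

**Lemma 6 (tracking).** Let $P_2\subseteq G\subseteq P_1$. Suppose that $G$ is closed under addition and under left and right multiplication by words. Suppose also that for each pumpable $v$ there is a $K$ with $\delta_K(v)\in G$. Then there is a definable map $\rho:\Sigma^*\to\Sigma^*$ with finite image such that
$$\rho(\varepsilon)=\varepsilon,\qquad \rho(u)a-\rho(ua)\in G\quad(u\in\Sigma^*,\ a\in\Sigma).$$

We call $\rho$ a *tracker* for $G$. The proof combines loop erasure with an induction on Green's $\mathcal J$-classes, as in proofs of Simon's factorization forest theorem [Sim] and its first-order version [BDK].

Recall that $x,y\in M$ are in the same $\mathcal J$-class if $MxM=MyM$. We use the standard *stability* property of finite monoids. If $x$ and $xy$ are in the same $\mathcal J$-class, then $x\in xyM$. Dually, if $x$ and $yx$ are, then $x\in Myx$.

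Call a word $z$ a *loop at* a word $T$ if $Tz$ ends with $T$ and $\mu(Tz)=\mu(T)$. The loops at $T$ form a monoid.

**Lemma 7.** Let $J$ be a $\mathcal J$-class. Let $T$ be a product of $2k+2$ words, where $T$ and each of these words have $\mu$-value in $J$. Then every loop $z$ at $T$ is pumpable. Moreover, if $Y$ is a product of loops at $T$, at least $K$ of which equal $z$, then
$$TY(z-1)-T\delta_K(z)\in P_2.$$

*Proof.* **Moving a loop.** Let $z$ be a loop at $X=X_1X_2$, with $\mu(X)\in J$, and write $Xz=z'X$. Both $X_1$ and $z'X_1$ are prefixes of $Xz$. Hence there is a word $c$ with
$$z'X_1=X_1c,\qquad cX_2=X_2z.$$
If $\mu(X_1)\in J$, stability gives $\mu(X_1)\in\mu(X)M$. Then $\mu(z'X_1)=\mu(X_1)$, so $c$ is a loop at $X_1$. Dually, if $\mu(X_2)\in J$, then $z$ is a loop at $X_2$.

**Inserting a loop.** Let $X=w_0\cdots w_k$, with $\mu(X)$ and all $\mu(w_i)$ in $J$, and let $z$ be a loop at $X$. We claim that $X(z-1)\in P_1$.

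Each prefix $w_0\cdots w_i$ has value in $J$. Apply the previous paragraph to this prefix, and then to its suffix $w_i$. We get a word $c_i$ with
$$Xz=w_0\cdots w_i\,c_i\,w_{i+1}\cdots w_k,\qquad\mu(w_ic_i)=\mu(w_i).$$
An occurrence of a motif in $X$ uses at most $k$ positions. Let $w_i$ be the first block that it avoids, and insert $c_i$ after that block. The result is an occurrence of the same motif in $Xz$.

This map is injective, because $i$ can be recovered from the image: $w_i$ is the first block of the prefix $X$ of $Xz$ that the image avoids. So $X\le Xz$, as claimed.

**Conclusion.** Write $T=T_1T_2$, with $k+1$ blocks in each half. For a loop $y$ at $T$, let $\hat y$ be the word with $\hat yT_2=T_2y$. It is a loop at $T_1$. For loops $x,y,x',z$ at $T$, write $Tx=pT$. The claim and (2) give
$$Tx(y-1)x'(z-1)=p\cdot T_1(\hat y-1)\cdot\widehat{x'}\cdot T_2(z-1)\in P_2.$$
Thus deleting the factor $y$ from $Y=xyx'$ subtracts an element of $P_2$ from $TY(z-1)$. Delete all factors except $K$ copies of $z$ to obtain the displayed assertion.

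Finally, if $z\neq\varepsilon$, then $z^n=qT_2$ for some large $n$ and some word $q$. Hence $\delta_n(z)=qT_2(z-1)\in P_1$. The empty word is trivially pumpable. ∎

*Proof of Lemma 6.* Choose ideals $M=I_0\supset I_1\supset\dots\supset\emptyset$ such that each successive difference is one $\mathcal J$-class. The languages
$$L_i=\{\varepsilon\}\cup\{w:\mu(w)\notin I_i\}$$
are definable and closed under factors. They increase from $\{\varepsilon\}$ to $\Sigma^*$.

We construct a tracker on each $L_i$, requiring $\rho(u)a-\rho(ua)\in G$ only when $ua\in L_i$. The case $L_0$ is trivial. Suppose that $\rho'$ is a tracker on $L'=L_{i-1}$, and put $L=L_i$ and $J=I_{i-1}\setminus I_i$. Since $G\subseteq P_1$, induction on length gives $\mu(\rho'(u))=\mu(u)$.

**Step 1: cutting into blocks.** The words of $L\setminus L'$ are the nonempty words with value in $J$. Call them *$J$-words*. In a word $w\in L$, every factor that contains a $J$-word is itself a $J$-word.

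Mark the last position of each inclusion-minimal interval of $w$ that spells a $J$-word. Whether a position is marked is definable, and depends only on the prefix ending there. Cutting after each mark gives
$$w=b_1\cdots b_nc,\qquad b_j=b_j'a_j\quad(a_j\in\Sigma).$$
The factors $b_j'$ and $c$ contain no marks, so they lie in $L'$.

Any $|M|+1$ consecutive blocks form a $J$-word. Suppose not. Then the minimal intervals ending at their $|M|+1$ marks all contain the position $x$ just before these blocks. Two of the intervals, $[p,q]$ and $[p',q']$ with $q<q'$, satisfy $\mu(w[p,x])=\mu(w[p',x])$. So $\mu(w[p',q])=\mu(w[p,q])\in J$, contradicting the minimality of $[p',q']$.

Put $\gamma_j=\rho'(b_j')a_j$. These words lie in the finite set $\Gamma=\rho'(L')\Sigma$. We regard $\Gamma$ as an alphabet, and evaluate words over it in $\Sigma^*$ by concatenation. Call a word over $\Gamma$ *smooth* if all its factors of $\Gamma$-length greater than $|M|$ have value in $J$. Since $\mu(\gamma_j)=\mu(b_j)$, the word $\gamma_1\cdots\gamma_n$ is smooth.

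**Step 2: a finite graph.** Put $h=(2k+2)(|M|+1)$. The vertices are the pairs $(m,T)$ with $T\in\Gamma^h$ smooth and $m\in J\cap M\mu(T)$. For $\gamma\in\Gamma$, let $T'$ be the suffix of $T\gamma$ of $\Gamma$-length $h$. Draw an edge labelled $\gamma$ from $(m,T)$ to $(m\mu(\gamma),T')$ whenever the latter is a vertex.

If $n\ge h$, the word $\gamma_1\cdots\gamma_n$ determines a walk through the vertices
$$x_j=\big(\mu(\gamma_1\cdots\gamma_j),\ \gamma_{j-h+1}\cdots\gamma_j\big),\qquad h\le j\le n.$$

The label $z$ of a closed walk at $(m,T)$ is a loop at $T$. Indeed, $Tz$ ends with $T$, we have $m\mu(z)=m$, and $\mu(T)\in Mm$ by stability. So Lemma 7 applies to $T$ and $z$.

By a *cycle* we mean a simple cycle with a specified starting vertex. There are finitely many cycles, and their labels are pumpable. Choose $K\ge1$ such that $\delta_K(z)\in G$ for every cycle label $z$.

**Step 3: delayed loop erasure.** Process the walk one edge at a time. Maintain a *frozen* walk $F$ starting at $x_h$, followed by a simple path $S$ ending at the current vertex. Initially both have length zero.

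Append the next edge to $S$. If $S$ is still simple, do nothing more. Otherwise $S=S'C$ for a cycle $C$, and there are two cases.

- **Freeze.** If $C$ has caused fewer than $K$ freezes, replace $F$ by $FS'C$ and reset $S$ to the path of length zero.
- **Erase.** Otherwise, replace $S$ by $S'$.

The number of freezes is at most $K$ times the number of cycles. Hence $FS$ has bounded length. For $n\ge h$, use the final values of $F$ and $S$ to define
$$\sigma(\gamma_1\cdots\gamma_n)=\gamma_1\cdots\gamma_h\cdot\operatorname{label}(FS).$$
For $n<h$, let $\sigma$ be the identity.

We claim that
$$\sigma(\gamma_1\cdots\gamma_{n})\,\gamma_{n+1}-\sigma(\gamma_1\cdots\gamma_{n+1})\in G. \tag{4}$$
The difference is zero unless a cycle $C$ is erased. In that case let $C$ start at $(m,T)$ and have label $z$. The walk $F$ contains $K$ disjoint occurrences of $C$. The part of $FS'$ that begins with the first occurrence is therefore a product of closed walks at $(m,T)$, at least $K$ of which equal $C$. Let $Y$ be its label.

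The difference in (4) is then $pTY(z-1)$ for some word $p$. By Lemma 7, it lies in $pT\delta_K(z)+P_2\subseteq G$.

Now define
$$\rho(w)=\sigma(\gamma_1\cdots\gamma_n)\,\rho'(c).$$
This map has finite image and sends $\varepsilon$ to $\varepsilon$. Let $wa\in L$. If the new position is unmarked, then
$$\rho(w)a-\rho(wa)=\sigma(\gamma_1\cdots\gamma_n)\big(\rho'(c)a-\rho'(ca)\big)\in G.$$
If it is marked, then $\gamma_{n+1}=\rho'(c)a$, and the difference is the one in (4).

**Step 4: definability.** The marks, the values $\gamma_j$ and $x_j$ attached to them, and $\rho'(c)$ are definable, by relativizing formulas to intervals. It suffices to show that Step 3 is first-order in these data.

First consider loop erasure without freezing, between times $i$ and $j$. Its result can be described by last visits. Let $i'\le j$ be the last time at which the walk visits $x_i$. If $i'=j$, the result has length zero. Otherwise it is the edge taken just after time $i'$, followed by the loop erasure between times $i'+1$ and $j$.

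The depth of this recursion is at most the number of vertices. So the result is first-order definable from $i$ and $j$. The same holds for the cycle, if any, that the next edge closes.

Now suppose that the previous freeze times and their cycles are given. Run loop erasure from the last freeze, or from time $h$ if there was none. The next freeze occurs at the first time when this process closes a cycle that appears fewer than $K$ times in the given list. This is a first-order condition.

There are boundedly many freezes, so they can all be defined successively, together with the frozen pieces and the final $S$. Hence $\rho$ is definable. ∎

## 4. Removing negative coefficients

The next proposition removes the negative coefficients of degree $d$, at the cost of changing terms of lower degree. We will apply it to a single vector, but the induction requires increasing sequences of vectors.

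**Proposition 8.** Let $0\le d\le\ell\le k$. Let $(\varphi_N)_{N\ge N_0}$ be vectors of degree at most $\ell$ with
$$\varphi_N\in C_{d+1},\qquad\varphi_{N+1}-\varphi_N\in C_d.$$
Suppose that for every $d$-test $\tau$, we have $\varphi_N(\tau_N)\ge0$ for all sufficiently large $N$, where the threshold may depend on $\tau$. Then for all sufficiently large $N$, the function $\varphi_N$ lies in $\mathcal N_\ell+\mathcal Z_{d-1}$.

*Proof.* For a tracker $\rho$, put $r(u,a)=\rho(u)a-\rho(ua)$. Telescoping, as in the residual transducers of [CDL, Lop], gives
$$\varphi(w)=\varphi(\rho(w))+\sum_{w=uaz}\big(r(u,a)\triangleright\varphi\big)(z) \tag{5}$$
for every vector $\varphi$. The element $r(u,a)$ takes finitely many values and depends definably on $u$.

Suppose that $L$ is definable, $a$ is a letter, and $\psi\in\mathcal N_j$. Then
$$w\mapsto\sum_{w=uaz,\ u\in L}\psi(z)$$
lies in $\mathcal N_{j+1}$: add a variable for the position of $a$, and relativize. The same holds with $\mathcal Z$ in place of $\mathcal N$. We use this to handle the sum in (5), and argue by induction on $d$.

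**The case $d=0$.** For large $N$, the function $\varphi_N$ is nonnegative on the finite set $W$. Since $\varphi_N\in C_1$, it is monotone for $\le$. So it is nonnegative on all words.

Take a tracker $\rho$ for $G=P_1$. Then $\varphi_N\circ\rho\in\mathcal N_0$. Each vector $r(u,a)\triangleright\varphi_N$ lies in $C_0$ and has degree at most $\ell-1$. By (5), $\varphi_N\in\mathcal N_\ell$.

**The case $d\ge1$.** Put $\mathcal K=\mathcal N_{\ell-1}+\mathcal Z_{d-2}$. Every vector in $C_{d-1}$ of degree at most $\ell-1$ represents a function in $\mathcal K$. Define
$$H=\{r\in P_1:\ \text{the function }r\triangleright\varphi_N\text{ lies in }\mathcal K\text{ for some }N\}.$$
For $r\in P_1$, (2) gives $r\triangleright(\varphi_{N+1}-\varphi_N)\in C_{d-1}$. So "some $N$" is equivalent here to "all large $N$", and $H$ is closed under addition. Also $P_2\subseteq H$, again by (2).

We claim that for all words $p,q$ and every pumpable $v$,
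$$p\,\delta_K(v)\,q\in H\quad\text{for all large }K. \tag{6}$$
Put $r_N=p\delta_N(v)q$ and $\psi_N=r_N\triangleright\varphi_N$. By (2) and (3), for large $N$ the vector $\psi_N$ lies in $C_d$, has degree at most $\ell-1$, and satisfies
$$\psi_{N+1}-\psi_N=r_{N+1}\triangleright(\varphi_{N+1}-\varphi_N)+(r_{N+1}-r_N)\triangleright\varphi_N\in C_{d-1}.$$
If $\tau$ is a $(d-1)$-test, then $(r_N\tau_N)_N$ is a $d$-test. Hence $\psi_N(\tau_N)=\varphi_N(r_N\tau_N)\ge0$ for large $N$. The induction hypothesis gives $\psi_K\in\mathcal K$ for large $K$, which proves (6).

Now define
$$G=\{r\in P_1:\ prq\in H\text{ for all words }p,q\}.$$
This set contains $P_2$ and is closed under addition and under multiplication by words on either side.

If $r\in P_1$, $p_0\le p$ and $q_0\le q$, then
$$prq-p_0rq_0=(p-p_0)rq+p_0r(q-q_0)\in P_2.$$
So membership in $G$ needs to be checked only for $p,q$ in the finite set $W$. By (6), each pumpable $v$ therefore has $\delta_K(v)\in G$ for some $K$.

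Lemma 6 now gives a tracker $\rho$ for $G$. The finitely many elements $r(u,a)$ lie in $G\subseteq H$. So for large $N$, all the functions $r(u,a)\triangleright\varphi_N$ lie in $\mathcal K$. The sum in (5) then lies in $\mathcal N_\ell+\mathcal Z_{d-1}$. The remaining term $\varphi_N\circ\rho$ lies in $\mathcal Z_0\subseteq\mathcal Z_{d-1}$. ∎

## 5. Proofs of Theorems 1–3

**Lemma 9.** Let $0\le d\le k$. Suppose that $f$ satisfies (c) and is represented by a vector in $C_{d+1}$. Then for every $d$-test $\tau$, we have $f(\tau_N)\ge0$ for all large $N$.

*Proof.* Choose $n$ so that the two memberships in (3) hold for each $v_i$ in the test and all $N\ge n$. Take $t>s\ge n$ from (c), and let $N\ge t$. Since $v_i^t-v_i^s=\sum_{j=s}^{t-1}\delta_j(v_i)$,
$$v_i^t-v_i^s\in P_1,\qquad(t-s)\delta_N(v_i)-(v_i^t-v_i^s)\in P_2.$$
Multiplying out and using (2) gives
$$(t-s)^d\tau_N-u_0(v_1^t-v_1^s)u_1\cdots(v_d^t-v_d^s)u_d\in P_{d+1}.$$
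The function $f$ is nonnegative on $P_{d+1}$, and by (c) it is nonnegative on the subtracted product. Hence $f(\tau_N)\ge0$. ∎

**Proof of Theorem 1.** The implication (b)⇒(a) holds because motif counts are ℕ-rational and, by the proof of Lemma 5, each $\#\chi$ is a sum of motif counts.

For (a)⇒(c), write $f(w)=\alpha A(w)\beta$ over ℕ. Colour each pair of integers $t>s\ge n$ by the signs of all entries of the matrices $A(v_i^t)-A(v_i^s)$. Ramsey's theorem gives an infinite homogeneous set. Its colour contains no negative sign, since ℕ has no infinite decreasing sequence. For a pair from this set, the value in (c) is a product of nonnegative matrices and vectors.

For (c)⇒(b), we show by downward induction that $f\in\mathcal N_k+\mathcal Z_d$ for $d=k,k-1,\dots,-1$. The case $d=k$ is the hypothesis. Given the statement for some $d\ge0$, Lemma 5 provides an admissible $\mu$ and a vector $\varphi\in C_{d+1}$ representing $f$. By Lemma 9, Proposition 8 applies to the constant sequence $\varphi_N=\varphi$. It gives $f\in\mathcal N_k+\mathcal Z_{d-1}$. The case $d=-1$ is (b). ∎

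**Proof of Theorem 2.** Compute $k$ with $f\in\mathcal Z_k^{\rm MSO}$ [CDL]. Equality of ℤ-rational series is decidable [BR]. We run two searches in parallel.

The first enumerates ℕ-weighted automata and stops when one computes $f$.

The second enumerates the following finite data, whose stated properties are decidable:

- a morphism $\mu$ into a finite monoid, and an integer $0\le d\le k$;
- a vector $\varphi\in C_{d+1}$ that represents $f$;
- a $d$-test $\tau$, with an integer $n$ such that $\delta_n(v_i)\in P_1$ for all $i$.

It stops when it finds data for which $f(\tau_N)<0$ for all large $N$.

This last condition is decidable too. For $N\ge(k+1)n$, the element $v_i^N(v_i-1)^{k+1}$ lies in $P_{k+1}$, where every motif count vanishes. So in this range each $\#\pi(\delta_N(v_i))$ is a polynomial in $N$ of degree at most $k$. By (1), $f(\tau_N)$ is a polynomial of degree at most $dk$ in the same range, and we can compute it by interpolation.

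If $f$ is ℕ-rational, the first search stops. The second does not, by Theorem 1 and Lemma 9.

If $f$ is not ℕ-rational, the least $d$ with $f\in\mathcal N_k+\mathcal Z_d$ satisfies $d\ge0$. Choose $\mu$ and $\varphi$ by Lemma 5. By Proposition 8 and the minimality of $d$, some $d$-test has $f(\tau_N)<0$ for infinitely many $N$. Since this sequence is eventually polynomial, it is eventually negative. So the second search stops. ∎

**Proof of Theorem 3.** A function in ℕPoly ∩ ℤSF is ℕ-rational and lies in some $\mathcal Z_k^{\rm FO}$. By Theorem 1, it lies in $\mathcal N_k^{\rm FO}$. The reverse inclusion is trivial. Within ℤPoly, membership in ℕPoly is decidable by Theorems 1 and 2, and membership in ℤSF is decidable by [CDL, Theorem V.8]. ∎

## 6. Undecidability: proof of Theorem 4

We construct a series that charges a quadratic penalty for each error in a proposed computation. The penalty for the first error grows exponentially with the rest of the word, and absorbs all later negative terms. Consequently, ℕ-rationality depends only on the error-free words.

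**An arithmetic iteration.** Fix a universal deterministic two-counter machine [Min], with states $0,\dots,s-1$. Following Minsky and Conway [Con], encode the configuration $(q,c_1,c_2)$ as $q+s\,2^{c_1}3^{c_2}$. Define $\theta:\mathbb N\to\mathbb N$ at $x=q+sy$, with $0\le q<s$, as follows. Here $p\in\{2,3\}$ is the prime of the counter used in state $q$.

- If $q$ halts, put $\theta(x)=x$.
- If $q$ increments and goes to $q'$, put $\theta(x)=q'+5psy$.
- If $q$ decrements and goes to $q'$, or goes to $q''$ when the counter is zero, put $\theta(x)=q'+5sy/p$ when $p\mid y$, and $\theta(x)=q''+5sy$ otherwise.

The map $\theta$ is affine on each residue class modulo $6s$. Along the orbit of an encoded configuration, the exponent of $5$ in $y$ counts steps. So the orbit is finite exactly when the machine halts. Fix an integer $B\ge2$ such that $(B-1)(x+1)\ge2\theta(x)$ for all $x$.

**The series.** For $n\in\mathbb N$, define $f_n:\{a,b\}^*\to\mathbb N$ by
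$$f_n(a^x)=0,\qquad f_n(a^xbz)=(x-n)^2B^{|z|}+f_{\theta(x)}(z). \tag{7}$$
It is nonzero because $f_n(a^{n+1}b)=1$.

Products of series below are Cauchy products. We use the closure of ℕ-rational series under sums, products, and stars of series with zero constant term [BR].

For an integer sequence $c(x)$, write $[c]=\sum_xc(x)\,a^xb$. Call $c$ *quasi-polynomial* if, for some modulus, it is eventually polynomial on each residue class. We need two facts.

**(A)** *If $c\ge0$ is quasi-polynomial, then $[c]$ is ℕ-rational.*

On a residue class, $c$ is eventually a polynomial $Q(y)$, where $y$ indexes the class. At a sufficiently large $y_0$, all its finite differences $\Delta^jQ(y_0)$ are nonnegative integers. Then $Q(y_0+y)=\sum_j\Delta^jQ(y_0)\binom yj$, and each sequence $\binom yj$ is ℕ-rational. The finitely many earlier values can be added separately.

**(B)** *If $c$ is quasi-polynomial and $c(x)\ge-1-(B-1)(x+1)$, then $[B^{x+1}+c]$ is ℕ-rational.*

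The number $B^{x+1}-1-(B-1)(x+1)$ counts strings of length $x+1$ over $\{0,\dots,B-1\}$ with at least two nonzero digits. It is therefore an ℕ-rational sequence. Apply (A) to the remainder.

Let $E(w)=B^{|w|}$, so that $E=a^*+[B^{x+1}]E$. Put
$$U=[1]E,\qquad V=[x]E,\qquad D=E-V=a^*+[B^{x+1}-x]E.$$
The series $E,U,V,D$ are all ℕ-rational. Equation (7) gives
$$f_n=f_0-2nV+n^2U. \tag{8}$$
Put $g_n=E+f_n$. Substituting (8) for $f_{\theta(x)}$ in (7) gives
$$f_n=[(x-n)^2-2\theta-1]E+[\theta^2]U+[2\theta]D+[1]g_0, \tag{9}$$
where $\theta$ abbreviates $\theta(x)$ and $\theta^2$ is its square.

**Every $g_n$ is ℕ-rational.** Adding $E$ to (9) gives $g_n=h_n+[1]g_0$, where
$$h_n=a^*+[B^{x+1}+(x-n)^2-2\theta-1]E+[\theta^2]U+[2\theta]D.$$
By (A), (B) and the choice of $B$, each $h_n$ is ℕ-rational. Hence so are $g_0=[1]^*h_0$ and every $g_n$.

In particular, $f_0=g_0-E$ is ℤ-rational. Take the direct sum of representations of $f_0$, $V$ and $U$. By (8), it represents every $f_n$, with fixed matrices and final vector, and with an initial vector computable from $n$.

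**A finite orbit gives an ℕ-rational series.** Let $f_n'$ be $f_n$ with its values on $a^nb\{a,b\}^*$ replaced by zero. We first show that $f_n'$ is ℕ-rational.

Choose $x_0>n$ such that $(x-n)^2\ge2\theta(x)+1$ for all $x\ge x_0$. The restriction of $f_n$ to the words $a^xbz$ with $x\ge x_0$ is given by (9), with all four sequences set to zero below $x_0$. It is ℕ-rational by (A). For each of the finitely many $x<x_0$ with $x\ne n$,
$$f_n(a^xbz)=\big((x-n)^2-1\big)E(z)+g_{\theta(x)}(z),$$
which is ℕ-rational as a function of $z$. So $f_n'$ is ℕ-rational.

By (7),
$$f_n=f_n'+a^nb\,f_{\theta(n)}. \tag{10}$$
Suppose that the orbit of $n$ is finite, so that it reaches a periodic point $m$. Iterating (10) around the period gives $f_m=F+wf_m$, with $F$ ℕ-rational and $w$ a nonempty word. Thus $f_m=w^*F$ is ℕ-rational. Applying (10) along the orbit from $n$ to $m$ shows that $f_n$ is ℕ-rational.

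**An infinite orbit gives a nonregular support.** Let $n_0=n$ and $n_{i+1}=\theta(n_i)$. By (7), the words that end in $b$ and on which $f_n$ vanishes are exactly
$$a^{n_0}b\,a^{n_1}b\cdots a^{n_j}b,\qquad j\ge0.$$
This language has just one word with each positive number of letters $b$. If the orbit is infinite, its blocks of letters $a$ have unbounded length. Pumping inside a long block shows that it is not regular. So the support of $f_n$ is not regular.

On the other hand, the support of an $\mathbb R_{\ge0}$-rational series is regular, since the positive entries of a representation define an automaton accepting it.

Finally, put $F_e=f_{n(e)}$, where $n(e)$ encodes an initial configuration that simulates the $e$-th Turing machine. ∎

## 7. Two consequences

A stationary process over a finite alphabet has *finite rank* if its word probabilities $\Pr(u)$ form an ℝ-rational series. It is a *hidden Markov process* if $\Pr(u)=\nu D(u)\mathbf 1$, where the matrices $D(a)$ are nonnegative and their sum is stochastic with stationary distribution $\nu$.

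Dharmadhikari [Dha] and Heller [Hel] characterized hidden Markov processes by the existence of an invariant polyhedral cone. We show that no such characterization can be decidable.

**Corollary 10.** Given a linear representation over ℚ of a stationary process on three letters, it is undecidable whether the process is hidden Markov.

*Proof.* Write $F_e(w)=\alpha A(w)\beta$. Choose a rational $\lambda>0$ with $\lambda(\|A(a)\|+\|A(b)\|)<1$, in the maximum row-sum norm. Replace the two matrices by $\lambda A(a)$ and $\lambda A(b)$. Then
$$S=\sum_wA(w)=(I-A(a)-A(b))^{-1}$$
is a computable rational matrix. Rescale $\alpha$ so that $\alpha S\beta=1$. Now $p(w)=\alpha A(w)\beta$ is a probability distribution with the same support as $F_e$, and $m=\sum_w(|w|+1)p(w)=\alpha S^2\beta$ is finite.

Consider the stationary renewal process made of independent blocks $wc$, where $w$ has law $p$ and $c$ is a new letter. Summing over the unseen parts of the first and last blocks gives
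$$\Pr(u)=m^{-1}\alpha S\,D(u)\,S\beta,\qquad D(a)=A(a),\quad D(b)=A(b),\quad D(c)=\beta\alpha. \tag{11}$$
This representation is rational and computable from $e$.

We have $\Pr(cwc)=p(w)/m$. So if the process is hidden Markov, the support of $F_e$ is regular, and machine $e$ halts.

Conversely, if machine $e$ halts, $p$ has a nonnegative representation. Delete its states that lie on no accepting path. Its matrix $S=\sum_wA(w)$ is then finite, because $\sum_wp(w)=1$, and $S\beta$ is strictly positive. After conjugating by a positive diagonal matrix, we may assume that $S\beta=\mathbf 1$.

Formula (11) holds for this representation too. The matrix $D(a)+D(b)+D(c)$ is now stochastic, and $m^{-1}\alpha S$ is a stationary distribution for it. So the process is hidden Markov. ∎

The second consequence concerns program invariants. Fijalkow et al. [FLOOPW] proved that the existence of a separating invariant is undecidable for linear programs without guards, when invariants are unions of polyhedra. Monniaux [Mon] recently proved undecidability for convex polyhedra, when transitions are given in linear arithmetic. Theorem 4 gives undecidability for convex polyhedra with just two fixed, unguarded linear updates and one safety inequality.

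**Corollary 11.** For the fixed $A(a),A(b),\beta$ of Theorem 4, the following is undecidable. Given an integer vector $\alpha$, is there a closed convex polyhedron that contains $\alpha$, is invariant under both matrices, and lies in $\{x:x\beta\ge0\}$?

*Proof.* By the classical cone argument, such a polyhedron exists exactly when $f(w)=\alpha A(w)\beta$ is $\mathbb R_{\ge0}$-rational.

If the polyhedron exists, the closed cone it generates is finitely generated and has the same three properties. Express $\alpha$ and the images of the generators as nonnegative combinations of the generators. This gives a nonnegative representation of $f$.

Conversely, take a nonnegative representation of $f$. The series computed from its individual states generate a polyhedral cone of nonnegative series. This cone contains $f$ and is closed under left quotients by letters. Its preimage under the linear map $x\mapsto(w\mapsto xA(w)\beta)$ is the required polyhedron. ∎

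## References

- **[BCDI]** M. Bläser, R. Curticapean, J. Dörfler, C. Ikenmeyer. *Which graph motif parameters count?* arXiv preprint, July 2025.
- **[BDK]** M. Bojańczyk, L. Daviaud, S. N. Krishna. *Regular and first-order list functions.* LICS 2018.
- **[BR]** J. Berstel, C. Reutenauer. *Noncommutative Rational Series with Applications.* Cambridge University Press, 2011.
- **[CDL]** T. Colcombet, G. Douéneau-Tabot, A. Lopez. *ℤ-polyregular functions.* LICS 2023; arXiv:2207.07450.
- **[Con]** J. H. Conway. *Unpredictable iterations.* Proc. Number Theory Conference, Boulder, 1972.
- **[Dha]** S. W. Dharmadhikari. *Sufficient conditions for a stationary process to be a function of a finite Markov chain.* Ann. Math. Statist. 34 (1963).
- **[DI]** J. Dörfler, C. Ikenmeyer. *Functional closure properties of finite ℕ-weighted automata.* ICALP 2024; arXiv:2404.14245.
- **[DT]** G. Douéneau-Tabot. *Optimization of string transducers.* PhD thesis, Université Paris Cité, 2023. Item numbers are as cited in [Lop].
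- **[FLOOPW]** N. Fijalkow, E. Lefaucheux, P. Ohlmann, J. Ouaknine, A. Pouly, J. Worrell. *On the Monniaux problem in abstract interpretation.* SAS 2019; arXiv:1907.08257.
- **[Hel]** A. Heller. *On stochastic processes derived from Markov chains.* Ann. Math. Statist. 36 (1965).
- **[Kar]** J. Karhumäki. *Remarks on commutative N-rational series.* Theoret. Comput. Sci. 5 (1977).
- **[KQ]** D. Kirsten, K. Quaas. *Recognizability of the support of recognizable series over the semiring of the integers is undecidable.* Inform. Process. Lett. 111 (2011).
- **[Lop]** A. Lopez. *Commutative ℕ-rational series of polynomial growth.* STACS 2025; full version arXiv:2404.02232.
- **[Min]** M. Minsky. *Computation: Finite and Infinite Machines.* Prentice-Hall, 1967.
- **[Mon]** D. Monniaux. *The existence of polyhedral invariants is undecidable for linear systems.* arXiv:2609.31146, 2026.
- **[Sim]** I. Simon. *Factorization forests of finite height.* Theoret. Comput. Sci. 72 (1990).
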